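\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\Pol}{\mathcal{P}}
\newcommand{\Hom}{\dot{\mathcal{P}}}
\newcommand{\Har}{\mathcal{H}}
\newcommand{\Co}{\mathcal{C}}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}

\title[Schauder estimates at the boundary]{A characterization of the domains with boundary Schauder estimates in Carnot groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every non integer $s>2$ we characterize the bounded open subsets of a Carnot group in which the Dirichlet problem for a sub-Laplacian type operator $L$ satisfies Schauder estimates of order $s$ up to the boundary. In general Carnot groups such estimates were known only at non characteristic points of boundaries which are regular in the Euclidean sense. We show that they hold if and only if the set has a defining function $\rho$ in the intrinsic H\"older class of order $s$ such that, at each characteristic point, $L\rho<0$ and the growth exponent of the tangent cone exceeds $s$. The sign condition alone gives global $C^{2,\alpha}$ estimates for small $\alpha$. Nothing is assumed on the step of the group or on the structure of the characteristic set.
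\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Aim of this work}
Our purpose is to determine in which open subsets of a Carnot group Schauder estimates hold up to the boundary.

Where some horizontal direction is transversal to the boundary, the estimates are known, provided that the boundary is regular in the Euclidean sense. At the remaining points, called characteristic, Jerison \cite{J2} discovered that they can fail even for an analytic boundary. These points cannot always be avoided: in the Heisenberg group every smooth domain homeomorphic to a ball has one. To our knowledge, no Schauder estimate at characteristic points is available in general Carnot groups, so that a global theory is missing even for a ball.

We give a necessary and sufficient condition, valid for arbitrary bounded open sets, in every Carnot group and at every non integer order larger than $2$.

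\subsection{Carnot groups}
Let $\G=(\R^n,\cdot)$ be a Carnot group of step $\kappa$, with Lie algebra $V^1\oplus\dots\oplus V^\kappa$ and dilations $\delta_r$. We fix a basis $X_1,\dots,X_m$ of $V^1$, and denote by $\nabla=(X_1,\dots,X_m)$ the horizontal gradient and by $d$ the Carnot--Carath\'eodory distance. We write $|y|=d(0,y)$, and $X^I=X_{i_1}\cdots X_{i_l}$, $|I|=l$, for $I\in\{1,\dots,m\}^l$. Let $\Pol_j$ be the space of polynomials of homogeneous degree at most $j$. The Taylor polynomial $T^j_xu$ is the element of $\Pol_j$ whose derivatives $X^I$, $|I|\le j$, agree at $x$ with those of $u$ (see \cite[Chapter 1]{FS}).

Let $\Omega$ be a bounded open set, and let $\sigma>0$ be a non integer with integer part $j$. We say that $u\in\Gamma^\sigma(\Omega)$ if $X^Iu$ is continuous in $\Omega$ for $|I|\le j$ and the norm
$\|u\|_{\sigma,\Omega}=\max_{|I|\le j}\sup_\Omega|X^Iu|+[u]_{\sigma,\Omega}$ is finite, where
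\begin{equation}\label{norm}
[u]_{\sigma,\Omega}=\max_{|I|\le j}\ \sup_{x\ne y\in\Omega}
\frac{|X^I(u-T^j_xu)(y)|}{d(x,y)^{\sigma-|I|}}.
\end{equation}
The derivatives, and with them $T_x^ju$, then extend continuously to $\bar\Omega$. This is Whitney's form of the Folland--Stein space $C^{j,\alpha}(\bar\Omega)$, $\alpha=\sigma-j$. The norm dominates the usual one and is equivalent to it on regular sets (Remark \ref{equiv}).

From now on $s>2$ is not an integer and $k$ is its integer part. We study operators
\begin{equation}\label{oper}
L=\sum_{i,j=1}^m a_{ij}X_iX_j+\sum_{i=1}^m b_iX_i,\qquad a_{ij},\,b_i\in\Gamma^{s-2},
\end{equation}
where the real matrix $a=(a_{ij})$ is symmetric and uniformly positive definite. For a constant matrix $A$ we set $L_A=\sum A_{ij}X_iX_j$.

\subsection{Schauder estimates at the boundary}
We consider the problem
\begin{equation}\label{dir}
Lu=f\ \text{ in }D,\qquad u=g\ \text{ on }\p D.
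\end{equation}
For smooth data, smoothness at non characteristic points is due to Kohn and Nirenberg \cite{KN} and Derridj \cite{De}. Jerison \cite{J1} proved Schauder estimates at such points in the Heisenberg group. Baldi, Citti and Cupini \cite[Theorem 1.1]{BCC} obtained the estimate of order $2+\alpha$ in Carnot groups, for $a=\mathrm{Id}$, at non characteristic points of a smooth boundary whose tangent horizontal fields satisfy H\"ormander's condition. Banerjee, Garofalo and Munive \cite{BGM1,BGM2} removed the last assumption. They reached every order $k+\alpha$, for operators with H\"older coefficients, near non characteristic boundaries of Euclidean class $C^{k,\alpha}$. See also \cite{CGS} for layer potentials, and the work of Street \cite{St1,St2} on general maximally subelliptic problems, again near non characteristic points.

The closest earlier work at characteristic points is \cite{J2}. It treats isolated characteristic points in the Heisenberg group, and relates regularity to the growth of harmonic functions in the model domains $\{t>M|z|^2\}$. More recently Abedin and Tralli \cite{AT} obtained a second order expansion at the characteristic point of $\{t>0\}$, for right hand sides in a weighted space.

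\begin{definition}
Let $D,V$ be open, with $V$ bounded. A \emph{defining function} for $D$ in $V$ is a function $\rho\in\Gamma^s(D\cap V)$ which is positive in $D\cap V$ and vanishes on $\p D\cap V$. We omit $V$ if $\bar D\subset V$. A point $p\in\p D\cap V$ is \emph{characteristic} for $\rho$ if $\nabla\rho(p)=0$.
\end{definition}

At a characteristic point the polynomial $P_p(y)=(T^2_p\rho)(py)$ is homogeneous of degree $2$, and $L_{a(p)}P_p=L\rho(p)$. We call $\Co_p=\{P_p>0\}$ the tangent cone. Its \emph{growth exponent} $\lambda(p)$ is the infimum of the $\mu>0$ for which there is a nonzero $v\in C(\overline{\Co_p})$ with
\begin{equation}\label{lambda}
L_{a(p)}v=0\ \text{ in }\Co_p,\qquad v=0\ \text{ on }\p\Co_p,\qquad |v(y)|\le C(1+|y|)^\mu .
\end{equation}
If there is no such $\mu$, for instance if $\Co_p$ is empty, we set $\lambda(p)=+\infty$. We will require at a boundary point $p$ one of the following conditions:
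\begin{itemize}
\item[(H1)] $\nabla\rho(p)\ne0$;
\item[(H2)] $\nabla\rho(p)=0$, \ $L\rho(p)<0$ \ and \ $\lambda(p)>s$.
\end{itemize}
Our main result is the following.

\begin{theorem}\label{main}
Let $D\subset\G$ be a bounded open set and let $L$ be as in \eqref{oper} on $D$. The following are equivalent.
\begin{itemize}
\item[(i)] For all $f\in\Gamma^{s-2}(D)$ and $g\in\Gamma^s(D)$, problem \eqref{dir} has a solution $u\in\Gamma^s(D)$.
\item[(ii)] $D$ has a defining function $\rho\in\Gamma^s(D)$ which satisfies {\rm(H1)} or {\rm(H2)} at each point of $\p D$.
\end{itemize}
In this case the solution is unique and
\begin{equation}\label{global}
\|u\|_{s,D}\le C\big(\|f\|_{s-2,D}+\|g\|_{s,D}\big).
\end{equation}
Moreover, in {\rm(ii)} one can then take any defining function with $L\rho<0$ at its characteristic points, for instance the torsion function, that is, the solution of $L\rho=-1$ vanishing on $\p D$.
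\end{theorem}

When (i) holds we say that $D$ admits Schauder estimates of order $s$. The sufficiency comes from a local result. By a \emph{solution} in $D\cap V$ we mean a bounded function in $\Gamma^s_{\rm loc}(D\cap V)\cap C(\bar D\cap V)$ which satisfies the equation.

\begin{theorem}\label{local}
Let $\rho$ be a defining function for $D$ in $V$, and let $p\in\p D\cap V$ satisfy {\rm(H1)} or {\rm(H2)}. There are a neighborhood $V'$ of $p$ and a constant $C$ such that every solution of $Lu=f$ in $D\cap V$ with $u=g$ on $\p D\cap V$ satisfies
\begin{equation}\label{locest}
\|u\|_{s,D\cap V'}\le C\Big(\sup_{D\cap V}|u|+\|f\|_{s-2,D\cap V}+\|g\|_{s,D\cap V}\Big).
\end{equation}
Under {\rm(H1)} the datum $g$ need only be defined on $\p D\cap V$. Its norm can be replaced by any $M_0$ such that for each $x\in\p D\cap V$ there is $G_x\in\Pol_k$ with
\begin{equation}\label{datum}
\sup_{B(x,1)}|G_x|\le M_0,\qquad |g-G_x|\le M_0\,d(x,\cdot)^s\ \text{ on }\p D\cap V.
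\end{equation}
\end{theorem}

Condition \eqref{datum} is clearly necessary for $u\in\Gamma^s$, so the class of boundary data cannot be enlarged. Already under (H1) the theorem extends the estimates of \cite{BCC,BGM2}, since the boundary is regular only in the intrinsic sense. For example, in the first Heisenberg group the surface $x+(|z|^4+t^2)^{s/4}=0$, $z=x+iy$, is allowed near $0$, and it is not of class $C^2$ if $s<4$. Under (H2) the characteristic set need not be discrete, and $D$ may have edges, conical points or cusps.

The inequality $L\rho<0$, which recalls the sign condition of Fichera \cite{Fi}, is enough by itself for small H\"older exponents.

\begin{corollary}\label{cor}
Let $D$ be a bounded open set.
\begin{itemize}
\item[(a)] If $D$ has a defining function with $L\rho<0$ at all its characteristic points, then there is $\alpha_0>0$ such that $D$ admits Schauder estimates of order $2+\alpha$ for all $\alpha\in(0,\alpha_0)$.
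\item[(b)] Let $D=\{\rho>0\}$, where $\rho$ is smooth and its Euclidean gradient does not vanish on $\p D$. Assume that the matrix $(X_iX_j\rho)$ is nonzero at each characteristic point, which is automatic if $\kappa\le2$. Then $D$ admits Schauder estimates of order $s$ if and only if $L\rho(p)<0$ and $\lambda(p)>s$ at each characteristic point $p$.
\end{itemize}
\end{corollary}

Thus all small Euclidean balls in any Carnot group admit global $C^{2,\alpha}$ estimates for some $\alpha>0$, while the Kor\'anyi ball of the Heisenberg group admits none (Section \ref{examples}). If $(X_iX_j\rho(p))=0$ for the smooth defining function, Theorem \ref{main} still applies, but one has to look for a better defining function (Example \ref{ex3}). We do not treat integer orders, orders below $2$, or general H\"ormander vector fields.

\subsection{Structure of the paper and sketch of the proofs}
Section \ref{s2} collects the notation and the known results we need.

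Section \ref{s3} studies the two possible blow-ups of the problem, on a half space and on a cone. The main observation is that, when $L\rho<0$, the defining function is itself a barrier. This gives compactness however singular the cone is.

In Section \ref{s4} we approximate a solution by products $\rho q$, with $q$ a polynomial. We use the compactness method of Caffarelli \cite{Ca} in the form given by De Silva and Savin \cite{DS}, which was brought to Carnot groups in \cite{BGM2} with the Riemannian distance from the boundary in place of $\rho$. The role of the exponent of a cone goes back to Kondrat'ev \cite{Ko}, and to \cite{J2} in the subelliptic setting.

Section \ref{s5} contains the proofs of the theorems. Seen from a boundary point $x$ close to a characteristic point, $D$ looks like a cone at scales above $|\nabla\rho(x)|$ and like a half space at scales below it. We match the two regimes with constants independent of $x$. For the converse we test the estimate on polynomials and on one homogeneous function, and obtain a supersolution on the cone.

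\section{Notations and known results}\label{s2}

\subsection{The subriemannian structure}
We use exponential coordinates $y=(y^{(1)},\dots,y^{(\kappa)})$, with $y^{(1)}=(y_1,\dots,y_m)$. In these coordinates
\begin{equation}\label{fields}
X_i=\p_{y_i}+\sum_{j>m}c_{ij}(y)\p_{y_j}
\end{equation}
with polynomial coefficients. The map $\delta_ry=(ry^{(1)},\dots,r^\kappa y^{(\kappa)})$ is an automorphism also for $r<0$, and $L_A$ commutes with $\delta_{-1}$. Balls for $d$ are denoted $B(x,r)$, and $B_r=B(0,r)$. The gauge
\[
N(y)=\Big(\sum_{j=1}^\kappa|y^{(j)}|_{\rm Eucl}^{2\kappa!/j}\Big)^{1/(2\kappa!)}
\]
is comparable to $|y|$ and smooth outside $0$, and $N^{2\kappa!}$ is a polynomial.

Let $\Hom_j$ be the space of homogeneous polynomials of degree $j$. For $\Pi\in\Pol_j$ we set $\|\Pi\|_{x,r}=\sup_{B(x,r)}|\Pi|$. Since $\Pol_j$ is finite dimensional and invariant under translations and dilations,
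\begin{equation}\label{poly}
\|\Pi\|_{x,r}\approx\max_{|I|\le j}r^{|I|}|X^I\Pi(x)|,\qquad
\|\Pi\|_{x,R}\le C(R/r)^j\|\Pi\|_{x,r}\quad(R\ge r).
\end{equation}
In particular, if $\sigma\ge j$, a bound $\|\Pi\|_{x,r}\le Mr^\sigma$ propagates to all larger radii, up to a constant factor. We will use this repeatedly.

We write $h^{x,r}(y)=h(x\delta_ry)$ and $D^{x,r}=\{y:x\delta_ry\in D\}$. The operator $L^{x,r}$ has coefficients $a_{ij}^{x,r}$ and $rb_i^{x,r}$, so that $L^{x,r}u^{x,r}=r^2(Lu)^{x,r}$.

\subsection{H\"older spaces}
Let $j$ be the integer part of $\sigma$. By \eqref{poly}, $[u]_{\sigma,\Omega}$ is comparable to the best constant $M$ in
\begin{equation}\label{whit}
\|T^j_xu-T^j_yu\|_{x,r}\le Mr^\sigma\qquad(x,y\in\bar\Omega,\ r\ge d(x,y)).
\end{equation}
The space $\Gamma^\sigma(\Omega)$ is an algebra by the Leibniz rule, it decreases as $\sigma$ grows, and $X_i$ maps it into $\Gamma^{\sigma-1}(\Omega)$ if $\sigma>1$. The seminorm of $u^{x,r}$ is $r^\sigma$ times that of $u$. If $0\in\bar\Omega$, $\Omega\subset B_1$ and $T^j_0u=0$, then $\|u\|_{\sigma,\Omega}\le2[u]_{\sigma,\Omega}$. We abbreviate
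\[
T_x=T_x^k\ \text{ on }\Gamma^s,\qquad J_x=T_x^{k-2}\ \text{ on }\Gamma^{s-2}.
\]
Note that $J_x(Lu)=J_x(LT_xu)$.

\begin{remark}\label{equiv}
Suppose that any two points $x,y\in\Omega'$ are joined in $\Omega$ by a horizontal curve of length at most $Cd(x,y)$. Integrating along it, we bound $\|u\|_{\sigma,\Omega'}$ by the usual H\"older norm on $\Omega$. This applies to $B(x,r)\subset B(x,2r)$, and to smooth connected domains in groups of step two \cite{MM}.

It also applies near a point satisfying (H1). Indeed, let $d(x,y)=r$ and move both points for a time $Kr$ along a field in $V^1$ which increases $\rho$. They arrive at distance at least $cKr$ from $\p D$ and, by the Campbell--Hausdorff formula, at distance at most $CK^{1-1/\kappa}r$ from each other. For large $K$ a geodesic joins them in $D$.
\end{remark}

\subsection{Known regularity results}
We use the weak maximum principle for $L$ on bounded open sets, H\"ormander's hypoellipticity theorem \cite{Ho}, and the following two results.

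\begin{theorem}[\cite{Xu,CH,BB}]\label{interior}
If $u\in\Gamma^s_{\rm loc}(B_1)$, then
\[
\|u\|_{s,B_{1/2}}\le C\big(\sup\nolimits_{B_1}|u|+\|Lu\|_{s-2,B_1}\big),
\]
where $C$ depends only on $\G$, $s$, the ellipticity of $a$ and the norms of the coefficients in $\Gamma^{s-2}(B_1)$.
\end{theorem}

\begin{theorem}[\cite{KN,De}; see also {\cite[Section 3]{BGM2}}]\label{KN}
Let $0\ne P\in\Hom_1$ and $H=\{P>0\}$. Let $v\in C(\bar H\cap B_1)$ satisfy $|v|\le1$, $L_Av=0$ in $H\cap B_1$, and $v=0$ on $\p H\cap B_1$. Then $v$ is smooth in $\bar H\cap B_{1/2}$, and each of its derivatives is bounded there by a constant independent of $v$.
\end{theorem}

\section{The Dirichlet problem on a half space and on a cone}\label{s3}

\subsection{Models and their perturbations}
\begin{definition}
A \emph{model} is a pair $(A,P)$, where $A$ is a symmetric positive definite matrix and either $0\neq P\in\Hom_1$ (\emph{flat} model, $\nu=1$), or $P\in\Hom_2$ and $L_AP<0$ (\emph{conical} model, $\nu=2$).

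A \emph{configuration} $(D,\rho,L)$ consists of an open set $D\subset B_1$ with $0\in\p D$, a defining function $\rho$ for $D$ in $B_1$, and an operator \eqref{oper} on $D$. It is \emph{$\e$-close} to $(A,P)$ if
\[
\|\rho-P\|_{s,D}+\sum\|a_{ij}-A_{ij}\|_{s-2,D}+\sum\|b_i\|_{s-2,D}\le\e .
\]
\end{definition}

For a given model we set $\Co=\{P>0\}$. We denote by $\Har(\Omega)$ the space of the $v\in C(\Omega)$ which vanish outside $\Co$ and solve $L_Av=0$ in $\Co\cap\Omega$. For a conical model, $\lambda$ is the exponent defined by \eqref{lambda} with $A,\Co$ in place of $a(p),\Co_p$.

The \emph{rescaling} of a configuration by $r\in(0,1]$ is $(D^{0,r}\cap B_1,\,r^{-\nu}\rho^{0,r},\,L^{0,r})$. Since $\rho(0)=0$, Taylor's formula shows that the rescaling of an $\e$-close configuration is
\begin{equation}\label{resc}
C_0\e\text{-close if }\nu=1,\qquad C_0\big(\e+|\nabla\rho(0)|/r\big)\text{-close if }\nu=2,
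\end{equation}
where $C_0\ge1$ depends only on $\G$ and $s$.

\begin{lemma}\label{compact}
Let $(D_j,\rho_j,L_j)$ be $\e_j$-close to a model, with $\e_j\to0$. Let $u_j$ be solutions in $D_j$ with
\[
|u_j|\le1,\qquad\|L_ju_j\|_{s-2,D_j}\le\e_j,\qquad|u_j|\le\e_j\ \text{ on }\p D_j\cap B_1 .
\]
Extend $u_j$ by zero outside $D_j$. Then a subsequence converges locally uniformly in $B_1$ to some $v\in\Har(B_1)$. Moreover $|v|\le CP^+$ in $B_{1/2}$, where $C$ depends only on the model.
\end{lemma}

\begin{proof}
In the conical case put $\psi_j=\rho_j$. In the flat case put $\psi_j=\rho_j-c\rho_j^2$, with $c>0$ so small that $\psi_j\ge0$; then $L_j\psi_j\to-2c\langle A\nabla P,\nabla P\rangle$ uniformly. In both cases, for large $j$,
\[
0\le\psi_j\le\rho_j,\qquad L_j\psi_j\le-c_0<0\quad\text{in }D_j .
\]
Fix $t\in(0,1/2)$ and $z\in D_j\cap B_{1-2t}$. Let $\varphi(y)=KN(z^{-1}y)^{2\kappa!}$, with $K=K(t)$ such that $\varphi\ge1$ on $\p B(z,t)$. Then $|L_j\varphi|\le K'$ in $D_j\cap B(z,t)$, with $K'$ independent of $j$ and $z$. The maximum principle in this set gives
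$|u_j|\le\e_j+\varphi+c_0^{-1}(K'+1)\psi_j$. Evaluating at $z$ we obtain
\begin{equation}\label{barrier}
|u_j|\le C_t(P^++\e_j)\quad\text{in }B_{1-2t}.
\end{equation}
Consider now a closed ball contained in $\Co\cap B_1$. On it $P>\e_j$ for large $j$, so it does not meet $\p D_j$. Hence it is either contained in $D_j$, or disjoint from $D_j$, and in the latter case $u_j=0$ on it. By Theorem \ref{interior} a subsequence converges locally uniformly in $\Co\cap B_1$, with its horizontal derivatives up to order two, to a solution of $L_Av=0$. Together with \eqref{barrier} this proves the lemma.
\end{proof}

Taking $(D_j,\rho_j,L_j)=(\Co\cap B_1,P,L_A)$, we see that uniformly bounded subsets of $\Har(B_1)$ are precompact for locally uniform convergence, and that
\begin{equation}\label{vP}
|v|\le CP^+\sup\nolimits_{B_1}|v|\quad\text{in }B_{1/2},\qquad v\in\Har(B_1).
\end{equation}

\subsection{Polynomial solutions}
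Given a model and a configuration, we define linear maps $S_0,S:\Pol_{k-\nu}\to\Pol_{k-2}$ by
\[
S_0q=L_A(Pq),\qquad Sq=J_0L(\rho q).
\]
If the configuration is $\e$-close to the model and $\e\le1$, then $\|S-S_0\|\le C\e$.

\begin{lemma}\label{fischer}
For a flat model $S_0$ is onto. For a conical model with $\lambda>s$ it is bijective. In both cases, for all sufficiently close configurations, $S$ has the same property and has a uniformly bounded right inverse.
\end{lemma}

\begin{proof}
We first adapt the classical argument of Brelot and Choquet \cite{BC} to prove the following claim: \emph{if $Q\ge0$ is a nonzero quadratic form in $y^{(1)}$, $q$ is a polynomial and $L_A(Qq)=0$, then $q=0$.}

After a change of basis of $V^1$ we have $Q=y_1^2+\dots+y_l^2$. Grade polynomials by their degree in $y'=(y_1,\dots,y_l)$, and suppose that $q$ has a nonzero lowest part $q_0$. By \eqref{fields}, the only part of $L_A$ which lowers this degree by two is $L'=\sum_{i,j\le l}A_{ij}\p_{y_i}\p_{y_j}$. Hence $L'(Qq_0)=0$. Fix the other variables and make a linear change of $y'$ which turns $L'$ into the Laplacian. Then $Qq_0$ is a homogeneous harmonic polynomial, so on the unit sphere it is orthogonal to $q_0$, which has lower degree. Thus $\int Qq_0^2=0$ and $q_0=0$, a contradiction.

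In the flat case, the claim with $Q=P^2$ shows that $q\mapsto L_A(P^2q)$ is injective on $\Pol_{k-2}$. It is therefore bijective, and $S_0$ is onto.

In the conical case it suffices to prove injectivity. Let $L_A(Pq)=0$. If $\Co=\emptyset$, then $-P$ is a nonnegative quadratic form in $y^{(1)}$ and the claim applies. Otherwise $Pq$ solves \eqref{lambda} with $\mu=k<\lambda$, so it vanishes on $\Co$ and $q=0$. The statement on $S$ follows by perturbation.
\end{proof}

\begin{lemma}\label{cone}
Let $P\in\Hom_2$ change sign, and let $\Co'$ be a connected component of $\Co=\{P>0\}$. Then $\Co=\Co'\cup\delta_{-1}\Co'$, and every zero of $P$ lies in the closure of $\{P<0\}$. A homogeneous polynomial $\Pi$ which vanishes on $\p\Co'$ is divisible by $P$.
\end{lemma}

\begin{proof}
Write $P=\langle\zeta,y^{(2)}\rangle+Q(y^{(1)})$. If $\zeta\ne0$, then $\{P=0\}$ is a graph and all assertions are clear. If $\zeta=0$, then $Q$ is indefinite, and $\{Q>0\}$ has either one component or two opposite ones. This gives the first two assertions.

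Since $\Pi\circ\delta_{-1}=\pm\Pi$, the polynomial $\Pi$ vanishes on all of $\p\Co$. In suitable linear coordinates $P=y_1^2-R$, where $R$ is independent of $y_1$ and is positive somewhere. Write $\Pi=Pq+y_1\Pi_1+\Pi_0$, with $\Pi_0,\Pi_1$ independent of $y_1$. Taking $y_1=\pm\sqrt R$ we find $\Pi_0=\Pi_1=0$ on the open set $\{R>0\}$, hence everywhere.
\end{proof}

In a conical model $P(0)=0$ and $L_AP<0$, so $P$ takes negative values. Lemma \ref{cone} therefore applies whenever $\Co\ne\emptyset$.

\subsection{The exponent of a cone}
In this subsection the model is conical. The first lemma is proved by a scaling argument in the spirit of Simon \cite{Si}.

\begin{lemma}\label{decay}
If $0<\mu<\lambda$, there is $C$ such that $\sup_{B_r}|v|\le Cr^\mu$ for all $r\le1$ and all $v\in\Har(B_1)$ with $|v|\le1$.
\end{lemma}

\begin{proof}
Otherwise there are such functions $v_j$ and numbers $t_j>0$ with
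\[
\Theta_j:=\sup_{t_j\le r\le1}r^{-\mu}\sup\nolimits_{B_r}|v_j|\to\infty .
\]
Choose $r_j\in[t_j,1]$ at which half of this supremum is reached. Then $r_j\to0$. The functions $w_j=\Theta_j^{-1}r_j^{-\mu}v_j\circ\delta_{r_j}$ satisfy $\sup_{B_1}|w_j|\ge1/2$, and $\sup_{B_R}|w_j|\le R^\mu$ for $1\le R\le1/r_j$. A subsequence converges locally uniformly to a nonzero $w\in\Har(\G)$ with $|w|\le(1+|y|)^\mu$. This contradicts $\mu<\lambda$.
\end{proof}

\begin{lemma}\label{super}
Let $\mu\ge2$ and let $\Co'$ be a component of $\Co$. Suppose that a function $U$ on $\Co'$, with continuous horizontal derivatives up to order two, satisfies
\[
0\le U\le KN^\mu,\qquad|\nabla U|\le KN^{\mu-1},\qquad L_AU\le-N^{\mu-2}.
\]
Then $\lambda\ge\mu+\gamma$, where $\gamma>0$ depends only on $\G$, $\mu$, $K$ and a bound for $|A|$.
\end{lemma}

\begin{proof}
Choose $\e>0$ with $\e|L_AN^\mu|\le\frac12N^{\mu-2}$, and set $W=(U+\e N^\mu)N^\gamma$. For $0<\gamma\le1$ we have $|\nabla N^\gamma|\le C\gamma N^{\gamma-1}$ and $|L_AN^\gamma|\le C\gamma N^{\gamma-2}$. Hence, if $\gamma$ is small,
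\[
L_AW\le\big(-\tfrac12+C\gamma\big)N^{\mu+\gamma-2}\le0,\qquad W\ge\e N^{\mu+\gamma}\quad\text{in }\Co'.
\]
Let $v\in\Har(\G)$ satisfy $|v|\le C(1+|y|)^{\mu'}$ with $\mu'<\mu+\gamma$. By the maximum principle, $|v|\le CR^{\mu'-\mu-\gamma}W$ in $\Co'\cap B_R$ for all $R\ge1$. Thus $v=0$ on $\Co'$. The same holds for $v\circ\delta_{-1}$, so $v=0$ by Lemma \ref{cone}.
\end{proof}

\section{Expansion of a solution at a boundary point}\label{s4}

\subsection{The non characteristic scales}
\begin{proposition}\label{flat}
Let $(D,\rho,L)$ be a configuration with $\|\rho\|_{s,D}$, $\|a_{ij}\|_{s-2,D}$, $\|b_i\|_{s-2,D}\le\Lambda$, $a\ge\Lambda^{-1}\mathrm{Id}$ and $|\nabla\rho(0)|\ge\Lambda^{-1}$. Let $u$ be a solution of $Lu=f$ in $D$ with
\[
\sup|u|+\|f\|_{s-2,D}\le M,\qquad|u(y)|\le M|y|^s\ \text{ on }\p D\cap B_1 .
\]
Then there is $\Pi\in\Pol_k$ such that, with $C=C(\G,s,\Lambda)$,
\[
\|\Pi\|_{0,1}\le CM,\qquad J_0(L\Pi-f)=0,\qquad|u-\Pi|\le CM|y|^s\ \text{ in }D.
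\]
\end{proposition}

\begin{proof}
\emph{Step 1: reduction.} It suffices to find, for each flat model, a number $\omega>0$ such that the conclusion holds for all $\omega$-close configurations, with a constant depending on the model. Indeed, the pairs $(a(0),T_0^1\rho)$ vary in a compact set of flat models. Moreover, the rescaling by $r$ approaches $(a(0),T^1_0\rho)$ as $r\to0$, at a rate depending only on $\Lambda$. By a finite covering argument there is $r=r(\G,s,\Lambda)$ such that the rescaling is $\omega$-close to one of finitely many models. For $|y|\ge r$ the estimate is trivial. From now on we fix a flat model $(A,P)$.

\emph{Step 2: improvement at one scale.} We claim that there are $\theta\in(0,\frac12)$, $\e>0$ and $C_1$ with the following property. If a configuration is $\e$-close and $w$ is a solution with
\begin{equation}\label{small}
|w|\le1,\qquad\|Lw\|_{s-2,D}\le\e,\qquad|w|\le\e\ \text{ on }\p D\cap B_1,
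\end{equation}
then there is $q\in\ker S$ with $\|q\|_{0,1}\le C_1$ and $|w-\rho q|\le\theta^s$ in $D\cap B_\theta$.

Let $v\in\Har(B_1)$, $|v|\le1$. By Theorem \ref{KN} it is smooth up to $\{P=0\}$. Its Taylor polynomial of homogeneous degree $k$ at $0$ vanishes on $\{P=0\}$ and is annihilated by $L_A$. It therefore equals $Pq_v$ with $q_v\in\ker S_0$, and
\[
\|q_v\|_{0,1}\le C_2,\qquad|v-P^+q_v|\le C_2|y|^{k+1}\ \text{ in }B_{1/2},
\]
with $C_2$ independent of $v$. Choose $\theta$ with $C_2\theta^{k+1}\le\theta^s/2$, and $C_1=C_2+1$.

Suppose the claim fails for a sequence $\e_j\to0$ and functions $w_j$. By Lemma \ref{compact} we may assume that $w_j\to v$ uniformly in $B_{1/2}$. Let $S_j$ be the maps of the corresponding configurations. Since $S_jq_v\to0$, Lemma \ref{fischer} provides $q_j\in\ker S_j$ with $q_j\to q_v$. Also $|\rho_j-P^+|\le\e_j$ in $D_j$. Hence $|w_j-\rho_jq_j|\le\theta^s/2+o(1)$ in $D_j\cap B_\theta$, a contradiction.

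\emph{Step 3: iteration.} Let the configuration be $\omega$-close, with $\omega\le\e/C_0$ to be chosen. By Lemma \ref{fischer} there is $q_*\in\Pol_{k-1}$ with $Sq_*=J_0f$ and $\|q_*\|_{0,1}\le CM$. We subtract $\rho q_*$ from $u$ and divide by a multiple of $M$. We can then assume
\[
|u|\le1,\quad J_0f=0,\quad[f]_{s-2,D}\le\e/4,\quad|u|\le\e|y|^s\ \text{ on }\p D\cap B_1 .
\]
Starting from $q_0=0$, we construct $q_i\in\ker S$ such that
\begin{equation}\label{iter}
|u-\rho q_i|\le\theta^{is}\ \text{ in }D\cap B_{\theta^i},\qquad
\|q_{i+1}-q_i\|_{0,\theta^i}\le C_1\theta^{i(s-1)}.
\end{equation}
Suppose that $q_0,\dots,q_i$ have been found. They have degree at most $k-1$, so \eqref{poly} gives $\|q_i\|_{0,1}\le CC_1\sum_{j\ge0}\theta^{j(s-k)}=:C_3$. The function $F=f-L(\rho q_i)$ has $J_0F=0$. The polynomial $L_A(Pq_i)\in\Pol_{k-2}$ has zero seminorm, and therefore
\[
[F]_{s-2,D}\le\e/4+[L(\rho q_i)-L_A(Pq_i)]_{s-2,D}\le\e/4+CC_3\omega\le\e/2,
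\]
if $\omega$ is small, independently of $i$.

Let $r=\theta^i$. By \eqref{resc} the rescaling by $r$ is $\e$-close. On it the function $w=r^{-s}(u-\rho q_i)^{0,r}$ satisfies \eqref{small}, because $L^{0,r}w=r^{2-s}F^{0,r}$. Step 2 gives a polynomial $q$, and $q_{i+1}=q_i+r^{s-1}q\circ\delta_{1/r}$ has the required properties.

By \eqref{iter} and \eqref{poly}, the $q_i$ converge to some $q_\infty\in\ker S$, and $\|q_\infty-q_i\|_{0,\theta^i}\le C\theta^{i(s-1)}$. As $\rho\le C|y|$, we obtain $|u-\rho q_\infty|\le C|y|^s$. Undoing the normalization, we take $\Pi=T_0(\rho(q_*+q_\infty))$.
\end{proof}

\subsection{The characteristic scales}
\begin{proposition}\label{conical}
Let $(A,P)$ be a conical model with $\lambda>s$. There are $\omega>0$ and $C$ with the following property. Let $(D,\rho,L)$ be $\omega$-close to $(A,P)$, and let $w$ be a solution in $D$ with
\[
w=0\ \text{ on }\p D\cap B_1,\qquad J_0(Lw)=0,\qquad\sup|w|+\|Lw\|_{s-2,D}\le M.
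\]
Then $\sup_{D\cap B_r}|w|\le CMr^s$ for all $r\in(0,1]$ with $r\ge|\nabla\rho(0)|$.
\end{proposition}

\begin{proof}
Apply Lemma \ref{decay} with $\mu\in(s,\lambda)$. We find $\theta\in(0,\frac12)$ such that $\sup_{B_\theta}|v|\le\theta^s/2$ for all $v\in\Har(B_1)$ with $|v|\le1$. By Lemma \ref{compact} and a contradiction argument, there is $\e>0$ such that, on $\e$-close configurations, \eqref{small} implies $|w|\le\theta^s$ in $D\cap B_\theta$.

Put $\omega=\e/(2C_0)$ and $\eta=|\nabla\rho(0)|$, and normalize $w$ so that $|w|\le1$ and $[Lw]_{s-2,D}\le\e/2$. By \eqref{resc} the rescaling by $r$ is $\e$-close if $\eta/\omega\le r\le1$. If in addition $|w|\le r^s$ in $D\cap B_r$, then $r^{-s}w^{0,r}$ satisfies \eqref{small}, and so $|w|\le(\theta r)^s$ in $D\cap B_{\theta r}$. By induction, $|w|\le\theta^{is}$ in $D\cap B_{\theta^i}$ whenever $i=0$ or $\theta^i\ge\eta/\omega$. The assertion follows, with a constant depending on $\theta$ and $\omega$.
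\end{proof}

\section{Schauder estimates at the boundary and their necessity}\label{s5}

Throughout this section $\eta(x)=|\nabla\rho(x)|$ and $\beta=\min\{1,s-2\}$. Since $s>2$, the gradient $\nabla\rho$ is Lipschitz continuous with respect to $d$.

\subsection{The local estimate}
\begin{lemma}\label{cork}
Let $\rho$ be a defining function for $D$ in $V$. There is $c\in(0,1)$ such that, if $x\in\p D$, $B(x,2r)\subset V$ and $0<r\le c\eta(x)$, then $D\cap B(x,r)$ contains a ball of radius $cr$.
\end{lemma}

\begin{proof}
Put $\eta=\eta(x)$. For small $c$ we have $|\nabla\rho-\nabla\rho(x)|\le\eta/2$ in $\bar D\cap B(x,2r)$. Let $\xi\in V^1$ be the unit vector in the direction of $\nabla\rho(x)$, and let $z\in D\cap B(x,r)$. Along the curve $z\exp(t\xi)$, $0\le t\le r/2$, the function $\rho$ increases at rate at least $\eta/2$ as long as the curve stays in $D$. Hence the curve never reaches $\p D$. Letting $z\to x$, we see that $y=x\exp(r\xi/2)$ belongs to $\bar D$ and $\rho(y)\ge\eta r/4$; in particular $y\in D$. On the other hand, Taylor's formula gives $\rho(y)\le C\eta\,d(y,x')$ for $x'\in\p D\cap B(x,r)$. So $d(y,\p D)\ge c'r$, and we decrease $c$ if necessary.
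\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{local}]
Let $M$ be the sum of the norms on the right of \eqref{locest}. We will fix $r_1\le1$ with $B(p,3r_1)\subset V$, and then $r_0\le r_1/4$. For all $x,x'\in\p D\cap B(p,r_0)$ we will find polynomials $\Pi_x\in\Pol_k$ such that
\begin{gather}
\|\Pi_x\|_{x,1}\le CM,\qquad J_x(L\Pi_x-f)=0,\label{A}\\
|u-\Pi_x|\le CM\,d(x,\cdot)^s\quad\text{in }D\cap B(x,r_1),\label{B}\\
\|\Pi_x-\Pi_{x'}\|_{x,r}\le CMr^s,\qquad r=d(x,x').\label{C}
\end{gather}
Observe first that \eqref{B} implies \eqref{C} when $r\le c\eta(x)$. Indeed $|\Pi_x-\Pi_{x'}|\le CMr^s$ on the ball given by Lemma \ref{cork}, and \eqref{poly} applies.

\emph{Step 1: the case {\rm(H1)}.} Choose $r_0$ so small that $\eta(x)\ge\eta(p)/2\ge2r_0/c$ for $x\in\p D\cap B(p,r_0)$. Let $G_x$ be as in \eqref{datum}; if $g\in\Gamma^s$, take $G_x=T_xg$. Proposition \ref{flat}, applied to $(u-G_x)^{x,r_1}$, gives \eqref{A} and \eqref{B}. Then \eqref{C} follows from the observation above.

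\emph{Step 2: the case {\rm(H2)}, construction of $\Pi_x$.} Subtracting $g$, we can assume that $g=0$. Consider the conical model $(a(p),P_p)$ and the configurations
\[
\mathfrak c_{x,r}=\big(D^{x,r}\cap B_1,\ r^{-2}\rho^{x,r},\ L^{x,r}\big).
\]
By Taylor's formula at $x$, the configuration $\mathfrak c_{x,r}$ is $\e$-close to the model with
\begin{equation}\label{close}
\e=C\Big(\frac{\eta(x)}r+\big(r+d(x,p)\big)^\beta\Big).
\end{equation}
Also $\eta(x)\le Cd(x,p)$. We can therefore fix $K\ge1$, then $r_1$, and then $r_0$, so that for all $x\in\p D\cap B(p,r_0)$ the following holds: $K\eta(x)\le r_1$, and Lemma \ref{fischer} and Proposition \ref{conical} apply to $\mathfrak c_{x,r}$ whenever $K\eta(x)\le r\le r_1$, $r>0$. For these $r$, Lemma \ref{fischer} reads
\begin{equation}\label{inv}
\|q\|_{x,r}\le C\|J_xL(\rho q)\|_{x,r},\qquad q\in\Pol_{k-2}.
\end{equation}
Taking $r=r_1$ we find $q_x\in\Pol_{k-2}$ with $\|q_x\|_{x,1}\le CM$ such that $w_x=u-\rho q_x$ satisfies $J_x(Lw_x)=0$. Clearly $\|Lw_x\|_{s-2,D\cap V}\le CM$. Proposition \ref{conical}, applied on $\mathfrak c_{x,r_1}$, gives
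\begin{equation}\label{outer}
\sup_{D\cap B(x,r)}|w_x|\le CMr^s\qquad(\eta(x)\le r\le r_1,\ r>0).
\end{equation}

If $\eta(x)=0$, set $R_x=0$. Otherwise let $\eta=\eta(x)$. The defining function of $\mathfrak c_{x,\eta}$ has a gradient of length $1$ at the origin, and by \eqref{close} its norm is bounded independently of $x$. By \eqref{outer} and $J_x(Lw_x)=0$, Proposition \ref{flat} applies to $\eta^{-s}w_x^{x,\eta}$ with bound $CM$. We obtain $R_x\in\Pol_k$ such that
\[
\|R_x\|_{x,\eta}\le CM\eta^s,\quad J_x(LR_x)=0,\quad|w_x-R_x|\le CM\,d(x,\cdot)^s\ \text{ in }D\cap B(x,\eta).
\]
Since $R_x$ has degree at most $k<s$, in both cases
\begin{equation}\label{Rx}
\|R_x\|_{x,r}\le CMr^s\qquad(r\ge\eta(x)).
\end{equation}
By \eqref{outer} and \eqref{Rx}, the bound on $w_x-R_x$ holds in all of $D\cap B(x,r_1)$. Hence
\[
\Pi_x=T_x(\rho q_x)+R_x
\]
satisfies \eqref{A} and \eqref{B}.

\emph{Step 3: the case {\rm(H2)}, proof of \eqref{C}.} We may assume $r=d(x,x')>c\eta(x)$. Then $\eta(x),\eta(x')\le Cr$, and by \eqref{Rx} both $R_x$ and $R_{x'}$ are bounded by $CMr^s$ on $B(x,r)$. Let $t=Kr/c$, so that $t\ge r$ and $t\ge K\eta(x)$. If $t>r_1$, then \eqref{C} follows from \eqref{A}. Otherwise put $q=q_x-q_{x'}$. Since $L(\rho q)=Lw_{x'}-Lw_x$ and $J_x(Lw_x)=J_{x'}(Lw_{x'})=0$, we have
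\[
J_xL(\rho q)=J_x(Lw_{x'})-J_{x'}(Lw_{x'}).
\]
Then \eqref{inv} and \eqref{whit} give $\|q\|_{x,t}\le CMt^{s-2}$. The function $t^{-2}\rho^{x,t}$ is bounded in $\Gamma^s$ by \eqref{close}, so $\|T_x(\rho q)\|_{x,t}\le CMt^s$. Finally, $\|T_x(\rho q_{x'})-T_{x'}(\rho q_{x'})\|_{x,r}\le CMr^s$ by \eqref{whit}. Adding these bounds we obtain \eqref{C}.

\emph{Step 4: conclusion in both cases.} Let $V'=B(p,r_0/2)$. For $y\in D\cap V'$ let $t=d(y,\p D)$, and let $x\in\p D\cap B(p,r_0)$ be a nearest point. In $B(y,t)\subset D$ we have $|u-\Pi_x|\le CMt^s$ by \eqref{B}. By \eqref{A}, the function $F=L(u-\Pi_x)$ has seminorm at most $CM$, and $|X^IF|\le CMt^{s-2-|I|}$ in $B(y,t)$ for $|I|\le k-2$. Theorem \ref{interior}, rescaled to $B(y,t)$, gives
\begin{equation}\label{int}
\|T_yu-\Pi_x\|_{y,t}\le CMt^s,\qquad[u]_{s,B(y,t/2)}\le CM.
\end{equation}
In particular $|X^Iu(y)|\le CM$ for $|I|\le k$.

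Let $y'\in D\cap V'$ be a second point, with corresponding $t'$ and $x'$, and put $r=d(y,y')$. We need $\|T_yu-T_{y'}u\|_{y,r}\le CMr^s$. If $r<\max\{t,t'\}/2$, this follows from the second bound in \eqref{int}. Otherwise $t,t'\le2r$ and $d(x,x')\le5r$. We then write
\[
T_yu-T_{y'}u=(T_yu-\Pi_x)+(\Pi_x-\Pi_{x'})+(\Pi_{x'}-T_{y'}u)
\]
and use \eqref{int}, \eqref{C} and \eqref{poly}. By \eqref{whit} the proof is complete.
\end{proof}

\subsection{Solvability of the Dirichlet problem}
\begin{lemma}\label{exist}
Let $D$ be bounded, with a defining function such that $L\rho<0$ at its characteristic points. For each $f\in\Gamma^{s-2}(D)$ there is a solution $u\in\Gamma^s_{\rm loc}(D)\cap C(\bar D)$ of $Lu=f$ which vanishes on $\p D$, and $\sup|u|\le C\sup|f|$.
\end{lemma}

\begin{proof}
We first construct a global barrier. By compactness, for large $K$ we have $L\rho-K\langle a\nabla\rho,\nabla\rho\rangle<0$ on $\p D$. Hence $\varphi=1-e^{-K\rho}$ satisfies $L\varphi\le-c$ in a layer $\{\rho\le t\}$, for some $c,t>0$. For suitable constants, $\chi=K_1-e^{K_2y_1}$ satisfies $\chi\ge1$ and $L\chi\le-c$ in $D$. For $\ell\ge1$ set $\psi=\ell\varphi\chi/(\ell\varphi+\chi)$. The function $(\xi_1,\xi_2)\mapsto\xi_1\xi_2/(\xi_1+\xi_2)$ is concave on the positive quadrant, so
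\[
L\psi\le\frac{\ell\chi^2L\varphi+\ell^2\varphi^2L\chi}{(\ell\varphi+\chi)^2}.
\]
The right hand side is at most $-c/2$ in the layer. Outside the layer it converges uniformly to $L\chi$ as $\ell\to\infty$. Fixing a large $\ell$ and multiplying by a constant, we get $\psi\in C(\bar D)$ with $\psi\ge0$, $L\psi\le-2$ in $D$, and $\psi=0$ on $\p D$.

Assume now $|f|\le1$, and exhaust $D$ by smooth open sets $D_j\subset\subset D$. Mollifying by group convolution, we obtain $L_j,f_j,\psi_j$ which are smooth near $\bar D_j$ and converge locally uniformly to $L,f,\psi$. We can arrange that $|f_j|\le1$, $\psi_j\ge0$ and $L_j\psi_j\le-3/2$ on $\bar D_j$. The coefficients of $L_j$ and the functions $f_j$ are locally bounded in $\Gamma^{s-2}$, uniformly in $j$.

Let $\Delta_E$ be the Euclidean Laplacian. For small $\e>0$, the solution of the elliptic problem $(L_j+\e\Delta_E)v=f_j$ in $D_j$, $v=0$ on $\p D_j$, satisfies $|v|\le\psi_j$. A weak$^*$ limit as $\e\to0$ is a distributional solution of $L_ju_j=f_j$ with $|u_j|\le\psi_j$, and it is smooth by H\"ormander's theorem. By Theorem \ref{interior}, a subsequence of $u_j$ converges to a solution $u\in\Gamma^s_{\rm loc}(D)$ with $|u|\le\psi$.
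\end{proof}

\subsection{Necessity of the conditions}
\begin{lemma}\label{tangent}
Let $\rho$ be a defining function for $D$, let $0$ be a characteristic point, and suppose that $P=P_0$ changes sign.
\begin{itemize}
\item[(a)] There is a component $\Co'$ of $\{P>0\}$ such that $\delta_rE\subset D$ for each compact $E\subset\Co'$ and all sufficiently small $r>0$.
\item[(b)] If $u\in\Gamma^s(D)$ vanishes on $\p D$ and $T_0u\ne0$, then the lowest nonzero homogeneous part $\Pi$ of $T_0u$ is divisible by $P$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) Fix $y$ with $P(y)>0$, and points $z_j\in D$ tending to $0$. Passing to a subsequence, and replacing $y$ by $\delta_{-1}y$ if necessary, we may assume $\langle\nabla\rho(z_j),y^{(1)}\rangle\ge0$. By Taylor's formula at $z_j$ there is $t_0>0$ such that, for large $j$,
\[
\rho(z_j\delta_ty)\ge\rho(z_j)+t^2P(y)/2\qquad\text{if }0\le t\le t_0\text{ and }z_j\delta_ty\in\bar D.
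\]
Hence the curve $z_j\delta_ty$ does not meet $\p D$, and it stays in $D$. In the limit, $\delta_ty\in\bar D$ and $\rho(\delta_ty)>0$ for $0<t\le t_0$, so $\delta_ty\in D$.

Let $\Co'$ be the component containing $y$. Enlarging $E$, we can assume that it is connected and contains $y$. Since $\rho=P+O(|\cdot|^{2+\beta})$ on $\bar D$, the set $\delta_rE$ does not meet $\p D$ for small $r$. It is therefore contained in $D$.

(b) Let $i$ be the degree of $\Pi$ and let $z\in\p\Co'$. By Lemma \ref{cone} there are $z'\in\Co'$ and $z''\in\{P<0\}$ arbitrarily close to $z$. For small $r$ we have $\delta_rz'\in D$ and $\delta_rz''\notin D$. So the segment $[z',z'']$ contains a point $z_r$ with $\delta_rz_r\in\p D$, and
\[
0=r^{-i}u(\delta_rz_r)=\Pi(z_r)+o(1)\qquad(r\to0).
\]
Thus $\Pi$ has a zero on the segment. It follows that $\Pi(z)=0$, and Lemma \ref{cone} applies.
\end{proof}

\begin{proposition}\label{necess}
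Assume {\rm(i)} of Theorem \ref{main}. Let $\rho$ be a defining function for $D$, and let $p$ be a characteristic point with $L\rho(p)<0$. Then $\lambda(p)>s$.
\end{proposition}

\begin{proof}
Translate $p$ to $0$, and put $A=a(0)$ and $P=P_0$. We can assume $\Co\ne\emptyset$, so that $P$ changes sign. Let $u\in\Gamma^s(D)$ vanish on $\p D$, with $T_0u\ne0$. By Lemma \ref{tangent}, the lowest part of $T_0u$ is $Pq$, with $0\ne q\in\Hom_i$ and $0\le i\le k-2$. Consequently
\begin{equation}\label{lowest}
J_0(Lu)=L_A(Pq)+\text{terms of degree larger than }i .
\end{equation}

We claim that $S_0:q\mapsto L_A(Pq)$ is bijective on $\Hom_j$ for $0\le j\le k-2$. Suppose this is known for all smaller degrees. Given $0\ne h\in\Hom_j$, use (i) to solve $Lu=h$ with $u=0$ on $\p D$. Then $J_0(Lu)=h$, so $T_0u\ne0$ and \eqref{lowest} holds. If $i>j$, it gives $h=0$. If $i<j$, it gives $S_0q=0$, against the inductive assumption. Hence $i=j$ and $S_0q=h$. So $S_0$ is onto $\Hom_j$, and the claim follows.

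Next solve $Lu=-N^{s-2}$ with $u=0$ on $\p D$. The right hand side belongs to $\Gamma^{s-2}(D)$, and its Taylor polynomial at $0$ vanishes. By \eqref{lowest} and the claim, $T_0u=0$. Hence $|X^Iu|\le CN^{s-|I|}$ in $D$ for $|I|\le k$. Also $u\ge0$ by the maximum principle.

Let $\Co'$ be as in Lemma \ref{tangent}. On each compact subset of $\Co'$ the functions $r^{-s}u\circ\delta_r$ are defined for small $r$ and are bounded in $\Gamma^s$. Along a sequence $r\to0$ they converge, with their horizontal derivatives up to order two, to a function $U$ on $\Co'$ such that
\[
0\le U\le CN^s,\qquad|\nabla U|\le CN^{s-1},\qquad L_AU=-N^{s-2}.
\]
Lemma \ref{super} gives $\lambda(0)>s$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{main}]
Assume (ii). Replacing $f$ by $f-Lg$ we reduce to $g=0$. Lemma \ref{exist} provides a solution with $\sup|u|\le C\sup|f|$, which is unique by the maximum principle. Cover $\bar D$ by finitely many open sets on which Theorem \ref{local} or Theorem \ref{interior} applies. Two points of $D$ which do not lie in a common set of the covering are at distance bounded from below, and for them the quotient in \eqref{norm} is controlled by the bounds on the derivatives. This proves (i) and \eqref{global}.

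Assume (i), and let $\tau\in\Gamma^s(D)$ solve $L\tau=-1$, $\tau=0$ on $\p D$. Then $\tau\ge0$. Moreover $\tau>0$ in $D$, since $L\tau\ge0$ at an interior minimum. So $\tau$ is a defining function with $L\tau<0$. Proposition \ref{necess} now gives (ii), as well as the last assertion of the theorem.
\end{proof}

\begin{proof}[\bf Proof of Corollary \ref{cor}]
(a) The characteristic set is compact, so $L\rho\le-c<0$ on it. At each characteristic point with nonempty cone we apply Lemma \ref{super} with $\mu=2$ and $U=P_p/|L\rho(p)|$. We obtain $\lambda(p)\ge2+\gamma$, with $\gamma>0$ independent of $p$. Theorem \ref{main} applies with $\alpha_0=\min\{\gamma,\beta\}$.

(b) If $\kappa\le2$, at a characteristic point some $[X_i,X_j]\rho$ is nonzero, which justifies the remark in the statement. By Theorem \ref{main} we only have to show that (i) implies $L\rho(p)<0$ at every characteristic point $p$. Translate $p$ to $0$ and put $A=a(0)$. By assumption $P=P_0\ne0$. If $P\le0$, then $-P$ is a nonzero nonnegative quadratic form in $y^{(1)}$, and $L\rho(0)=L_AP<0$.

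Suppose then that $\Co=\{P>0\}$ is not empty. Let $\tau$ be the torsion function, and let $\Pi$ be the lowest part of $T_0\tau$. Its degree is $1$ or $2$, because $\tau(0)=0$ and $L\tau(0)=-1$; if the degree is $2$, then $L_A\Pi=-1$. Since $D=\{\rho>0\}$, for $y\in\Co$ we have $\delta_ry\in D$ when $r$ is small. Hence $\Pi\ge0$ on $\Co$.

If $P\ge0$, then $\Co$ is dense and $\Pi\ge0$ everywhere. So $\Pi$ has degree $2$ and $L_A\Pi\ge0$, a contradiction. Therefore $P$ changes sign. By Lemma \ref{tangent} we get $\Pi=cP$ with $c>0$, and $L\rho(0)=L_AP=-1/c<0$.
\end{proof}

\subsection{Examples}\label{examples}
\begin{example}
In any Carnot group let $\rho=R^2-|y-y_0|^2_{\rm Eucl}$, and let $L$ be defined near $y_0$. On $\{\rho\ge0\}$ we have
$L\rho=-2\sum a_{ij}\langle X_i,X_j\rangle_{\rm Eucl}+O(R)$, which is negative for small $R$. By Corollary \ref{cor}(a), small Euclidean balls admit Schauder estimates of order $2+\alpha$ for small $\alpha$.
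\end{example}

\begin{example}
In the Heisenberg group $\mathbb C^l\times\R$, with $z=x+iy$, let $L$ be the sum of the squares of the fields $\p_{x_j}+2y_j\p_t$ and $\p_{y_j}-2x_j\p_t$. For the Kor\'anyi ball we have $\rho=1-|z|^4-t^2$, and $\nabla\rho=0$, $L\rho=0$ at the poles. By Corollary \ref{cor}(b), it admits Schauder estimates of no order $s>2$.

For the Euclidean ball, $\rho=R^2-|z|^2-t^2$, the characteristic points are the two poles and $L\rho<0$. Up to a symmetry, the tangent cone is given by $P=2Rt-|z|^2$; it is one of the model domains of \cite{J2}. On functions of $(\varsigma,t)$, $\varsigma=|z|^2$, we have
\[
L=4\varsigma\Big(\p_\varsigma^2+\frac l\varsigma\p_\varsigma+\p_t^2\Big),
\]
and the operator in brackets is the Laplacian of $\R^{l+1}\times\R$ on functions of $(|\xi|,t)$. Let $h(|\xi|,t)$ be the positive homogeneous harmonic function in the circular cone $\{2Rt>|\xi|\}$ which vanishes on its boundary, and let $\vartheta(R)$ be its degree. Then $v=h(|z|^2,t)$ solves \eqref{lambda} with $\mu=2\vartheta$, and $v\ge cPN^{2\vartheta-2}$ by Hopf's lemma.

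If $w$ solves \eqref{lambda} with $\mu<2\vartheta$, then \eqref{vP} gives $|w|\le Cr^{\mu-2}P$ in $\Co\cap\bar B_r$ for $r\ge1$. By the maximum principle $|w|\le Cr^{\mu-2\vartheta}v$ in $\Co\cap B_r$, and so $w=0$. Hence $\lambda=2\vartheta(R)$, and the ball admits Schauder estimates of order $s$ exactly when $s<2\vartheta(R)$. For instance, if $2R=\sqrt{l+1}$, then $h=(l+1)t^2-|\xi|^2$ and the range is $s<4$.
\end{example}

\begin{example}\label{ex3}
In higher step, the sign of $L\rho$ for a smooth defining function does not settle the question. On $\R^7$ consider the generators $X_1=\p_x$ and $X_2=\sum_{j=0}^5\frac{x^j}{j!}\p_{y_j}$ of a filiform group, and let $L=X_1^2+X_2^2$. Put $t=y_5$ and $D=\{t>x^4\}$. The horizontal gradient and Hessian of $t-x^4$ vanish at $0$. We show that Theorem \ref{local} nevertheless applies at $0$, for $2<s<3$, with $\rho=\sqrt t-x^2$.

Let $h=\sqrt t$ and $w=t^{1/4}$. Where $|x|\le4w$ and $w$ is bounded, a direct computation gives $X^Ih=O(w^{4-|I|})$ for $1\le|I|\le3$. Along a horizontal curve of length $r$ issuing from a point of $D$, the variable $t$ changes by at most $(w+r)^5r/120$, where $w$ is evaluated at the initial point. Take two points of $D$ near $0$ at distance $r$.

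If $r\le w$, then along a geodesic joining them $t$ changes by at most one half of its value, and the third derivatives of $h$ stay bounded. If $r\ge w$, the two values of $h$ differ by $O(r^3)$, and $X^Ih=O(r^{4-|I|})$ at both points for $|I|=1,2$. In both cases the numerators in \eqref{norm} are $O(r^{3-|I|})$. Hence $\rho$ is a defining function of class $\Gamma^s$ near $0$. It has $P_0=-x^2$, so $L\rho(0)=-2$ and $\lambda(0)=+\infty$, and (H2) holds.
\end{example}

\end{document}
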